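\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\m}{\mathfrak m}\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}\newcommand{\q}{\mathfrak q}\newcommand{\g}{\mathfrak g}
\newcommand{\X}{\mathbf X}\newcommand{\Y}{\mathbf Y}
\newcommand{\G}{\mathbf G}\newcommand{\K}{\mathbf K}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\St}{\mathrm{St}}\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Pol}{\mathrm{Pol}}\newcommand{\Fl}{\mathrm{Fl}}\newcommand{\Frac}{\mathrm{Frac}}
\newcommand{\Ms}{M^{\mathrm{sp}}}\newcommand{\Ma}{M^{\mathrm{aut}}}
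\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent{\bf #1}}

\begin{document}
\title[Smooth distinction for the Galois pair]{Smooth distinction for $p$-adic $(\GL_N(E),\GL_N(F))$: a spectral model and relevant multisegments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/F$ be a quadratic extension of $p$-adic fields. We give a necessary and sufficient condition for an arbitrary irreducible smooth representation of $\GL_N(E)$ to have a non-zero $\GL_N(F)$-invariant linear form. It follows from a relative Kazhdan--Lusztig theorem: on every self-dual cuspidal line, all the groups $\Ext^j_{\GL_N(F)}(\pi,\C)$ are computed by the constant sheaf on the space of self-adjoint Langlands parameters.

We deduce a necessary condition and a sufficient condition in terms of a self-adjoint and a skew-adjoint operator that commute. We also determine how distinction behaves under the Zelevinsky involution. The new ingredients are a rigidity theorem for the module of coinvariants, a vanishing cycle argument, and wall-crossing among self-dual stability conditions.
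\end{abstract}
\maketitle

\part{Introduction}

\section{Background}

Chan \cite{Ch22} determined $\Hom_{\GL_N}(\pi,\pi')$ for all irreducible representations $\pi$ of $\GL_{N+1}$ and $\pi'$ of $\GL_N$ over a $p$-adic field. As he notes, this settles the smooth distinction problem for one spherical variety, the one attached to the Rankin--Selberg $L$-function. We treat the variety attached to the Asai $L$-function.

Let $E/F$ be a quadratic extension of $p$-adic fields, with conjugation $\sigma$ and quadratic character $\eta$. Put $G=\GL_N(E)$ and $H=\GL_N(F)$. A smooth complex representation $\pi$ of $G$ is \emph{distinguished} if $\Hom_H(\pi,\C)\neq0$, and \emph{$\eta$-distinguished} if $\Hom_H(\pi,\eta\circ\det)\ne0$. Write $\pi^\theta$ for the contragredient of $\pi\circ\sigma$. For irreducible $\pi$, Flicker \cite{Fl91} proved that $\dim\Hom_H(\pi,\C)\le1$, and that distinction forces $\pi\cong\pi^\theta$. The converse fails. The distinguished representations have been determined in the following classes:
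\begin{enumerate}
\item discrete series, by Kable, Anandavardhanan--Kable--Tandon, Anandavardhanan--Rajan and Matringe \cite{Ka04,AKT04,AR05,Ma09};
\item generic representations and unitary representations, by Matringe \cite{Ma11,Ma14};
\item ladder representations, by Gurevich \cite{Gu15}, and irreducible products of ladders, by Gurevich--Ma--Mitra \cite{GMM18}.
\end{enumerate}
We know of no earlier criterion for a general irreducible representation.

The shape of our answer is the one predicted by relative Langlands duality \cite{Pr15,SV17,BZSV24}. A relative Kazhdan--Lusztig isomorphism for the Iwahori invariants of $\GL_{2N}/\mathrm{Sp}_{2N}$ is due to Shtotland \cite{Sh26}. Our commuting pairs are modelled on Yun's moment map description of Gan--Gross--Prasad relevance \cite{GGP20} and on the programme of Lapid and M\'inguez \cite{LM25}. Droschl \cite{Dr26} applies vanishing cycles to the conjectures of that programme.

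\section{Relevant multisegments}

\subsection{Basic notations}
Let $\nu=|\det|_E$, and let $\times$ be normalized parabolic induction. By Lemma \ref{lines}, it is enough to treat one $\theta$-stable cuspidal line. We therefore fix a cuspidal $\rho\cong\rho^\theta$ and a set of \emph{letters} $I$, equal to $\Z$ or $\frac12+\Z$. Put $\rho_i=\nu^i\rho$ for $i\in I$.

For a segment $[a,b]$ in $I$, let $\St[a,b]$ be the generalized Steinberg representation. For a multisegment $\m$, let $L(\m)$ be the Langlands quotient and $L(\m^t)$ its image under the Zelevinsky involution \cite{Ze80,MW86}. The map $\theta\colon i\mapsto -i$ acts on segments and multisegments, and its fixed points are called \emph{self-dual}. The \emph{sign} $\eps$ of the line is $+1$ if $\St[0,0]$, respectively $\St[-\frac12,\frac12]$, is distinguished, and $-1$ otherwise.

A \emph{word of} $\pi$ is a sequence $w=(w_1,\dots,w_n)$ such that $\rho_{w_1}\boxtimes\dots\boxtimes\rho_{w_n}$ occurs in a Jacquet module of $\pi$. For example, $\St[a,b]$ has the single word $(b,\dots,a)$. The \emph{content} of a word is the vector $d=(d_i)$ of multiplicities of its letters.

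\subsection{The spectral side}
Fix a content $d=\theta d$ with $n$ letters. Let $V=\bigoplus V_i$ have graded dimension $d$ and carry a non-degenerate $\eps$-symmetric form pairing $V_i$ with $V_{-i}$. Such a form exists unless $\eps=-1$ and $d_0$ is odd. In that case the geometric lemma shows that there is no $H$-homology (Section \ref{aut}, Step 1), and we exclude it.

Let $\G=\prod\GL(V_i)$, with Lie algebra $\g$, and let $\K\subset\G$ be the isometry group. Let $\X$ and $\Y$ be the spaces of endomorphisms of $V$ of degree $1$ and $-1$. We write $\dagger$ for the adjoint and use superscripts $\pm$ for its eigenspaces. The $\G$-orbits in $\X$ and $\Y$ are indexed by their Jordan \emph{types}, which are multisegments. Let $\IC_\m$ be the intersection complex of the orbit $O_\m\subset\X$. Put
\[
\Lambda=\{(x,\xi)\in\X\times\Y: x\xi=\xi x\},\qquad
\Lambda^\eps=\Lambda\cap(\X^+\times\Y^-).
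\]
Let $C_\m$ be the irreducible component of $\Lambda$ whose general point has $x$ of type $\m$. That point has $\xi$ of type $\m^t$ \cite{MW86}. Let $\Lambda^\eps_\m\subset\Lambda^\eps$ be the locus where $x$ has type $\m$.

Two points of $\X^+$, or of $\Lambda^\eps$, that are conjugate under some $g\in\G$ are conjugate under $\K$. Indeed, one corrects $g$ by a square root of $g^\dagger g$ that is a polynomial in $g^\dagger g$.

\begin{definition}
A multisegment $\m$ is \emph{relevant} if some $(x,\xi)\in\Lambda^\eps$ has types $(\m,\m^t)$. It is \emph{strongly relevant} if $\Lambda^\eps_\m$ contains a non-empty open subset of $\Lambda^\eps$.
\end{definition}

\section{Main results and techniques}

\subsection{Main results}
Representations of finite length with content $d$ correspond to finite-dimensional modules over the completed algebra $R=\Ext^*_\G(\mathcal L,\mathcal L)$, where $\mathcal L$ is Lusztig's sheaf on $\X$ (Section \ref{klr}). We write this correspondence as $\pi\mapsto[\pi]$. Let $\Ms$ be the completion of the $R$-module $\Ext^*_\K(\C_{\X^+},\mathcal L)$.

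\begin{theorem}\label{A}
For every $\pi$ of finite length with content $d$, and every $j$,
\[
\Ext^j_H(\pi,\C)\cong\mathrm{Tor}_j^R(\Ms,[\pi])^*.
\]
\end{theorem}

\begin{theorem}\label{B}
The representation $L(\m)$ is distinguished if and only if, for some $j$, there is a $\K$-equivariant morphism $\C_{\X^+}\to\IC_\m[j]$ that is not a sum of composites
\[
\C_{\X^+}\longrightarrow\IC_\n[j-k]\longrightarrow\IC_\m[j]
\]
with $k>0$ and the second arrow $\G$-equivariant. In particular, the answer depends only on $\m$ and $\eps$.
\end{theorem}

\begin{theorem}\label{C}
If $\m$ is strongly relevant, then $L(\m)$ is distinguished. If $L(\m)$ is distinguished, then $\m$ is relevant.
\end{theorem}

\begin{corollary}\label{D}
Let $\m$ be self-dual.
\begin{enumerate}
\item If $I=\Z$, then $L(\m)$ is distinguished if and only if $L(\m^t)$ is. If $I=\frac12+\Z$, then $L(\m)$ is distinguished if and only if $L(\m^t)$ is $\eta$-distinguished.
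\item If $\eps=-1$ and $\m$ has no self-dual segment, then $L(\m)$ is distinguished. The converse holds when the segments of $\m$ are distinct.
\item If $I=\Z$, $\eps=1$ and every segment of $\m$ containing $0$ is self-dual, then $L(\m)$ is distinguished.
\item If $C_\m$ has an open orbit of indecomposable pairs, then $L(\m)$ is distinguished or $\eta$-distinguished.
\end{enumerate}
\end{corollary}

Theorem \ref{B} is exact for all irreducible representations. It can be decided by finite linear algebra, because $\Ms$ is generated by the explicit polynomials \eqref{euler}. It is not a combinatorial rule, and we do not claim that either condition of Theorem \ref{C} is exact in general.

\subsection{Examples}
\begin{enumerate}
\item Let $\m=a[-\frac12,\frac12]+r([\frac12]+[-\frac12])$. Then $x$ and $\xi$ are bilinear forms of opposite symmetry. Both notions of relevance say that $r$ is even if $\eps=1$, and that $a$ is even if $\eps=-1$. This agrees with \cite{Ma14}.
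\item Let $\m=[1,2]+[-1,1]+[0]+[-2,-1]$. This is Leclerc's example \cite{Le03}, for which $L(\m)\times L(\m)$ is reducible. By Corollary \ref{D}(3), it is distinguished when $\rho$ is.
\end{enumerate}

\subsection{Outline of proofs}
The $H$-coinvariants of the universal induced representations form an $R$-module $\Ma$. Both $\Ma$ and $\Ms$ are lattices in the same generic fibre. They need not be reflexive, so a comparison in codimension one is not enough. We show instead that each is generated by distinguished elements, which come from open $H$-orbits on one side and closed $\K$-orbits on the other. These elements \emph{are} determined in codimension one. This gives Theorems \ref{A} and \ref{B} (Part 3).

For sufficiency, a strongly relevant multisegment provides a linear function that vanishes on $\X^+$ and has an isolated critical point along it. For necessity, we move a self-dual stability condition from the Langlands chamber to the Zelevinsky chamber. The path avoids the cone on which $\pi$ is semistable, so induction applies at every wall (Part 4).

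\part{Preliminaries}

\section{Results on distinction}

\subsection{Known results}
We use the following facts.

\smallskip\noindent
{\bf (D1)} Every bi-$H$-invariant distribution on $G$ is invariant under $g\mapsto\sigma(g)^{-1}$. For irreducible $\pi$ we have $\dim\Hom_H(\pi,\C)\le1$, and distinction implies $\pi\cong\pi^\theta$ \cite{Fl91}.

\smallskip\noindent
{\bf (D2)} A product of distinguished representations is distinguished. So is $\tau\times\tau^\theta$ for irreducible $\tau$ \cite[Section 2]{Ma14}.

\smallskip\noindent
{\bf (D3)} The representation $\rho$ is distinguished or $\eta$-distinguished, but not both. The unitary Speh representation built from segments of length $a$ on $\rho$ is distinguished if and only if $\rho$ is $\eta^{a-1}$-distinguished. A product of such Speh representations is distinguished if and only if each factor that is not distinguished occurs an even number of times \cite{Ka04,AKT04,Ma09,Ma14}.

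\smallskip\noindent
{\bf (D4)} (Geometric lemma \cite{Ma11,Of17}.) Let $\tau_j$ be smooth representations of $\GL_{N_j}(E)$. The orbits of $H$ on the flag variety filter $\tau_1\times\dots\times\tau_r$. The graded pieces are indexed by the symmetric matrices $(N_{jk})$ with row sums $N_j$. By Shapiro's lemma, the $H$-homology of a piece is the homology of the normalized Jacquet module $\boxtimes_j r_{(N_{j1},\dots,N_{jr})}(\tau_j)$. The acting group is the product of the groups $\GL_{N_{jj}}(F)$ and of the groups $\GL_{N_{jk}}(E)$ for $j<k$, the latter acting on the blocks $(j,k)$ and $(k,j)$ by $(g,\sigma g)$. If $N_j=N_{r+1-j}$ for all $j$, the antidiagonal matrix gives the open orbit.

\begin{lemma}\label{lines}
Write an irreducible $\pi$ as a product of representations $\pi_\ell$ supported on distinct cuspidal lines $\ell$. Then $\pi$ is distinguished if and only if $\pi_{\theta\ell}\cong\pi_\ell^\theta$ for all $\ell$, and $\pi_\ell$ is distinguished whenever $\theta\ell=\ell$.
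\end{lemma}
\begin{proof}
In (D4), only the matrix that pairs each $\ell$ with $\theta\ell$ can carry an invariant form. The converse is (D2).
\end{proof}

\subsection{A reduction}
A real linear form $\varphi$ on contents is \emph{antisymmetric} if $\varphi\circ\theta=-\varphi$. For any linear form $\psi$, let $h_\pi(\psi)\ge0$ be the maximum of $\psi$ on the initial subwords of the words of $\pi$.

\begin{lemma}\label{red}
Let $\pi$ be irreducible and distinguished, and let $\varphi$ be antisymmetric with $h_\pi(\varphi)>0$. Then a Jacquet module of $\pi$ has an irreducible quotient $\tau_+\boxtimes\pi_0\boxtimes\tau_-$, with $\tau_+$ of non-zero content, such that:
\begin{enumerate}
\item $\varphi>0$ on non-empty final subwords of $\tau_+$, and $\varphi<0$ on non-empty initial subwords of $\tau_-$;
\item $\varphi\le 0$ on initial subwords of $\pi_0$, and $\varphi=0$ on its content;
\item $\pi$ is a quotient of $\tau_-\times\pi_0\times\tau_+$, and every non-zero invariant form on this product is non-zero on the piece of the open orbit;
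\item $\tau_-\cong\tau_+^\theta$, and $\pi_0$ is distinguished.
\end{enumerate}
\end{lemma}
\begin{proof}
Cut first at a longest initial subword that maximizes $\varphi$. Then cut the first factor at a shortest such subword. This gives (1) and (2). Frobenius reciprocity embeds $\pi$ in $\tau_+\times\pi_0\times\tau_-$, and the Gelfand--Kazhdan involution gives the quotient map in (3).

Consider a piece of (D4) that carries an invariant form. Its blocks have contents $\beta_{jk}$ with $\beta_{kj}=\theta\beta_{jk}$. Since $\varphi(\beta_{11})=0$, (1) gives $\beta_{11}=0$. Then $\beta_{12}$ is initial in $\tau_-$ and $\beta_{21}$ is initial in $\pi_0$. So $\varphi(\beta_{12})=-\varphi(\beta_{21})\ge0$, which forces $\beta_{12}=0$. In the same way $\beta_{33}=\beta_{32}=0$. Only the open orbit remains, and (3) and (4) follow.
\end{proof}

\section{The quiver Hecke algebra}\label{klr}

For a word $w$ of content $d$, let $\Fl_w$ be the variety of graded complete flags $F_\bullet$ of $V$ with $F_k/F_{k-1}$ in degree $w_k$. Let $\widetilde\X_w$ be the vector bundle of pairs $(x,F_\bullet)$ with $xF_k\subset F_{k-1}$. Let $\mathcal L_w$ be the direct image of its constant sheaf in $\X$, shifted by its dimension, and put $\mathcal L=\bigoplus\mathcal L_w$. Then $\mathcal L=\bigoplus L_\m\otimes\IC_\m$, and the graded spaces $L_\m$ are the simple $R$-modules. Each $\IC_\m$ has stalks in degrees of one parity. The fibres of $\widetilde\X_w\to\X$ have no odd homology.

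We recall some standard facts \cite{CG97,Ro08,VV11,Kat14}. The algebra $R$ has idempotents $e(w)$ and elements $y_1,\dots,y_n$. It acts faithfully on $\Pol=\bigoplus\Pol_w$, where $\Pol_w=\C[[y_1,\dots,y_n]]$. Its centre $S$ is the power series ring in the power sums $p_{i,j}=\sum_{w_k=i}y_k^j$ with $1\le j\le d_i$. An anti-involution fixing the $e(w)$ and $y_k$ identifies left and right modules.

There are elements $t_k\in R$ that map $\Pol_w$ to $\Pol_{s_kw}$ by exchanging $y_k$ and $y_{k+1}$. When $w_{k+1}=w_k+1$, and only then, they also multiply by $\pm(y_k-y_{k+1})$.

We say that positions $j\neq k$ \emph{collide} at a prime if it contains $y_j-y_k$. Let $\mathfrak D\subset\mathrm{Spec}\,S$ be the locus where two positions with $|w_j-w_k|=1$ collide. Outside $\mathfrak D$ we have $R=\mathrm{End}_S(\Pol)$. So there every module has the form $M=\Pol\otimes_SM^\flat$ for an $S$-module $M^\flat$.

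Let $\mathcal I(w)$ be the universal unramified deformation of $\rho_{w_n}\times\dots\times\rho_{w_1}$. It is projective, and it lives over $\C[z_1^{\pm1},\dots,z_n^{\pm1}]$. Write $\mathcal I(w)_z$ for its specializations. Complete at $z=1$ and put $y_k=\log z_k$. The following is known \cite{He11,BrK09,Ro08,CG97}:
\begin{itemize}
\item there is an equivalence $\pi\mapsto[\pi]$ under which the completion of $\mathcal I(w)$ becomes $Re(w)$, and $[L(\m)]=L_\m$;
\item $S$ is the completed Bernstein centre;
\item for $w_k\ne w_{k+1}$, the element $t_k$ is, up to a unit, the rank one intertwining operator normalized to be regular and non-zero.
\end{itemize}

\part{The spectral model}

\section{Rigidity of period modules}

Let $\bar S=S/(p_{i,j}-(-1)^jp_{-i,j})$. This is a power series ring, the completion of $H^*(B\K)$.

An involution $s$ of $\{1,\dots,n\}$ is \emph{$w$-admissible} if $w_{s(k)}=-w_k$ for all $k$, and $s$ has no fixed point when $\eps=-1$. Put $J_s=(y_k+y_{s(k)})_k$ and $\mathcal O_s=\Pol_w/J_s$. Call $s$ \emph{full} if it has at most one fixed point. If $s$ is full, then $\mathcal O_s$ is a torsion-free $\bar S$-module, and otherwise it is torsion. The generic fibre of $\Pol_w\otimes_S\bar S$ is $\prod_{s\text{ full}}\Frac\,\mathcal O_s$. No $J_s$ lies over $\mathfrak D$.

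Put $k'=n+1-k$ and $h=\lfloor n/2\rfloor$. A word $w$ is \emph{symmetric} if $s_0\colon k\mapsto k'$ is $w$-admissible. We then write $\mathcal O_w$ for $\mathcal O_{s_0}$. The centralizer of $s_0$ acts on $\bigsqcup_w\mathrm{Spec}\,\mathcal O_w$, with quotient $\mathrm{Spec}\,\bar S$. It is generated by the elements $g=s_ks_{n-k}$ for $k<h$ and by the transposition $g=(h,h')$. Let $t_g$ be the product of the $t_k$ along a reduced expression of $g$.

The element $t_g^2e(w)$ is a unit of $\mathcal O_w$ except in three cases:
\begin{enumerate}
\item[(a)] $g=s_ks_{n-k}$ and $|w_k-w_{k+1}|=1$. It is $\ell^2$, with $\ell=y_k-y_{k+1}$.
\item[(b)] $g=(h,h')$, $n$ is odd and $w_h=\pm1$. It is $\ell^2$, with $\ell=y_h$.
\item[(c)] $g=(h,h')$, $n$ is even and $w_h=\pm\frac12$. It is $\ell=y_h$.
\end{enumerate}
These equalities hold up to a unit.

\begin{definition}
A \emph{period module} is an $R$-module $M$, on which $S$ acts through $\bar S$, with the following properties.
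\begin{enumerate}
\item[(M1)] Each $e(w)M$ has a filtration by $\Pol_w$-submodules whose graded pieces are the $\mathcal O_s$, one for each $w$-admissible $s$, in order of decreasing length. For symmetric $w$, we denote by $u_w$ a generator of the first piece $\mathcal O_w\subset e(w)M$.
\item[(M2)] $M$ is torsion-free over $\bar S$.
\item[(M3)] Write $t_gu_w=\gamma_{g,w}u_{gw}$ with $\gamma_{g,w}\in\Frac\,\mathcal O_{gw}$. Then $\gamma_{g,w}$ vanishes along $\ell=0$ in cases (a) and (b), and in case (c) when $w_h=-\eps/2$.
\end{enumerate}
\end{definition}

Here $\gamma_{g,w}$ exists because, by (M1), the annihilator of $J_{s_0}$ in the generic fibre of $e(gw)M$ is a line over $\Frac\,\mathcal O_{gw}$.

\begin{proposition}\label{rigid}
Let $M$ and $M'$ be period modules. There is an isomorphism of their generic fibres under which $\mathcal O_wu_w=\mathcal O_wu'_w$ for all symmetric $w$. If $\mathfrak D$ is empty and both modules have a simple head, it carries $M$ onto $M'$.
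\end{proposition}

\begin{proof}
\step{Step 1: The generic fibre.}
By (M1), the modules $M^\flat$ and $M'^\flat$ have generic rank one. By (M2), we may view $M$ and $M'$ inside $\Pol\otimes_S\Frac\,\bar S$. Put $r_w=u_w/u'_w\in\Frac\,\mathcal O_w$.

We claim that for each height one prime $\p$ of $\bar S$ there is $f_\p\in\Frac\,\bar S$ with
\[
\mathrm{ord}_\q\,r_w=\mathrm{ord}_\q\,f_\p
\]
for all symmetric $w$ and all primes $\q$ of $\mathcal O_w$ over $\p$. Since $\bar S$ is factorial, one $f$ then works for every $\p$. After replacing $M'$ by $fM'$, each $r_w$ is a unit, as required.

\step{Step 2: Primes outside $\mathfrak D$.}
Here $M^\flat_\p$ and $M'^\flat_\p$ are lattices of rank one, so $M_\p=f_\p M'_\p$ for some $f_\p$. It suffices to show that the index of $\mathcal O_wu_w$ in its saturation at $\q$ does not depend on $M$. This index is the length of the $\bar S$-torsion in
\[
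Q=(e(w)M/\mathcal O_wu_w)_\q .
\]
The module $Q$ is cyclic over $\Pol_w$ localized at $\q$. It is filtered by the $\mathcal O_s$ with $s\neq s_0$ and $J_s\subset\q$. These $s$ are all full, so that the index is $0$, unless $\eps=1$ and $\q=(y_k)$ with $w_k=0$ and $k\ne k'$.

In the exceptional case, if $n$ is even then $Q$ has length one, and the index is $1$. If $n$ is odd, then $Q$ has two full pieces followed by a last piece of length one. A non-zero torsion element would map onto the last piece, and would therefore generate the cyclic module $Q$. This is impossible, so the index is $0$.

If $\mathfrak D$ is empty and the heads are simple, then $M^\flat$ and $M'^\flat$ are cyclic, hence free. Agreement at all $\p$ then gives the last assertion of the proposition.

\step{Step 3: Primes in $\mathfrak D$.}
At such a prime $\q$, no two equal letters collide. So $\q$ is unramified over $\p$, and $s_0$ is the only admissible $s$ with $J_s\subset\q$. Thus $u_w$ generates $e(w)M$ at $\q$. It follows that the $\gamma_{g,w}$ are regular at all primes over $\p$.

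The product of $\gamma_{g,gw}$ and $g(\gamma_{g,w})$ is $t_g^2e(w)$. Together with (M3), this determines the order of every $\gamma_{g,w}$ at these primes. The orders are therefore the same for $M$ and $M'$. Now
\[
r_{gw}=g(r_w)\,\gamma'_{g,w}/\gamma_{g,w},
\]
and the centralizer of $s_0$ is transitive on the pairs $(w,\q)$ over $\p$. Hence $\mathrm{ord}_\q\, r_w$ is independent of $(w,\q)$, which proves the claim.
\end{proof}

\section{The spectral module}\label{sp}

Let $Z_w\subset\widetilde\X_w$ be the preimage of $\X^+$. Then $e(w)\Ms$ is the completion of $H^{BM}_\K(Z_w)$. For symmetric $w$, let $Z_w^{\mathrm{iso}}\subset Z_w$ be the locus where $F_k^\perp=F_{n-k}$ for all $k$. Let $c_w$ be its fundamental class.

\begin{proposition}\label{spec}
The module $\Ms$ is a period module with $u_w=c_w$. It is generated by the $c_w$.
\end{proposition}

\begin{proof}
\step{Step 1: (M1).}
The $\K$-orbits on $\Fl_w$ are indexed by the relative position of $F_\bullet$ and $F_\bullet^\perp$, which is a $w$-admissible involution $s$. The orbits with $s$ of length at least a given number form a closed set. The reductive part of the stabilizer has one factor $\C^\times$ for each transposition of $s$ and one factor $\{\pm1\}$ for each fixed point.

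Over an orbit, $Z_w$ is a vector bundle, whose completed equivariant homology is $\mathcal O_s$. All this homology is even, so we obtain the filtration. The first piece is generated by $c_w$.

\step{Step 2: (M2).}
Push-forward to $\widetilde\X_w$ gives an $R$-linear map $\Ms\to\Pol\otimes_S\bar S$. A point of $\widetilde\X_w\setminus Z_w$ has $x\neq0$. By the localization theorem, the map is therefore an isomorphism outside $\mathfrak D$. By (M1), no associated prime of $\Ms$ lies over $\mathfrak D$. So the map is injective, and its target is free over $\bar S$.

\step{Step 3: (M3).}
The image of $c_w$ vanishes in $\mathcal O_s$ for every full $s\ne s_0$. In $\mathcal O_w$ it is the Euler class of the normal bundle of $Z_w^{\mathrm{iso}}$ in $\widetilde\X_w$. Up to a non-zero constant, this class is
\begin{equation}\label{euler}
\prod (y_j-y_k).
\end{equation}
The product runs over the pairs $j<k$ with $w_j-w_k\in\{0,1\}$, taken modulo $(j,k)\sim(k',j')$. The pairs $(j,j')$ are omitted when $w_j=0$ and $\eps=-1$, and when $w_j=\frac12$ and $\eps=1$.

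Consider cases (a) and (b). If $g$ reverses decreasing letters, then $t_g$ only permutes the variables, and $c_w$ has one factor $\ell$ more than $c_{gw}$. If $g$ reverses increasing letters, then $t_g$ contributes $\ell^2$, and $c_{gw}$ has the extra factor. In both situations $\gamma_{g,w}$ is a constant multiple of $\ell$.

In case (c) with $w_h=\frac12$ and $\eps=-1$, the factor $\ell$ comes from $c_w$. With $w_h=-\frac12$ and $\eps=1$, it comes from $t_g$.

\step{Step 4: Generation.}
Filter $\Ms$ by the $\K$-orbits of $\X^+$. Let $x\in\X^+$ have type $\m$, and let $\Fl(x)$ be the union of the fibres of the $\widetilde\X_w$ over $x$. The graded piece at $x$ is $H^{BM}_{\K_x}(\Fl(x))$. It is even, so the filtration is exact.

The reductive part of $\K_x\subset\G_x$ is a product of inclusions $\mathrm O_a\subset\GL_a$, $\mathrm{Sp}_a\subset\GL_a$ and $\GL_a\subset\GL_a\times\GL_a$. Hence $H^*(B\G_x)\to H^*(B\K_x)$ is surjective, and the graded piece is a quotient of $H^{BM}_{\G_x}(\Fl(x))$. By parity vanishing, the latter is a quotient of the projective cover $\Ext^*_\G(\IC_\m,\mathcal L)$ of $L_\m$. So any class with non-zero image under the map from the costalk $H_*(\Fl(x))$ to the stalk of $\mathcal L$ at $x$ generates the graded piece.

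We now construct such a class. Let $w$ consist of three parts:
\begin{itemize}
\item the words $(b,\dots,a)$ of the segments of $\m$ with $a+b<0$, in increasing order of $a+b$;
\item the letters of the self-dual segments of $\m$, in decreasing order;
\item the mirror image of the first part.
\end{itemize}
This word is symmetric. A segment has no non-trivial extension with a submodule whose value of $a+b$ is at most its own. Therefore $\mathcal L_w$ is supported on $\overline{O_\m}$, and its costalk and stalk at $x$ agree.

The space $V$ is the orthogonal sum of the self-dual Jordan blocks of $x$ and a hyperbolic space on the remaining blocks. So $x$ preserves an isotropic flag of type $w$. The class $c_w$ is supported over $\overline{O_\m}$. At $x$ it gives a non-zero effective cycle in the projective variety $\Fl(x)$, so it has non-zero image in the stalk. Induction on the orbit finishes the proof.
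\end{proof}

\section{The module of coinvariants}\label{aut}

Let $\Ma$ be the sum over $w$ of the completions of the coinvariant spaces $\mathcal I(w)_H$. It is an $R$-module, and $\pi_H=\Ma\otimes_R[\pi]$.

\begin{proposition}\label{autprop}
The module $\Ma$ is a period module. It is generated by the $u_w$.
\end{proposition}

\begin{proof}
\step{Step 1: (M1).}
Apply (D4) to $\mathcal I(w)$. By cuspidality, only the matrices given by involutions $s$ have any homology. The inducing representation is projective, so these pieces have homology only in degree zero.

A transposition $(j,k)$ contributes a rank one module on the subvariety of $(z_j,z_k)$ where the two twisted cuspidal representations are exchanged by $\theta$. Near $z=1$, this subvariety is $y_j+y_k=0$ if $w_j=-w_k$, and it is empty otherwise. By (D1), a fixed point $k$ contributes $\C$, supported at $y_k=0$, if $\rho_{w_k}$ is distinguished. Otherwise it contributes nothing.

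So the completed piece is $\mathcal O_s$ for admissible $s$, and zero for all other $s$. Larger orbits give submodules, which gives the stated order. For symmetric $w$, the element $u_w$ comes from the sections supported on the open orbit.

\step{Step 2: The centre.}
An element $\zeta$ of the Bernstein centre acts on $C_c^\infty(H\backslash G)$. This action is determined by the bi-$H$-invariant distribution $f\mapsto\int_H\zeta*f$. The map $g\mapsto\sigma(g)^{-1}$ exchanges the distributions attached to $\zeta$ and to $\zeta\circ\theta$. By (D1), the two elements act in the same way. Hence $S$ acts on $\Ma$ through $\bar S$.

\step{Step 3: (M2).}
The associated primes of $e(w)\Ma$ are among the $J_s$. At a general point $z$ of the subtorus corresponding to $J_s$, the representation $\mathcal I(w)_z$ is irreducible. By (D1), its coinvariants have dimension at most one. So $e(w)\Ma$ is cyclic at $J_s$.

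Since $J_s$ does not lie over $\mathfrak D$, the module $(\Ma)^\flat$ is cyclic at the prime below $J_s$. It has generic rank one, so it is free there. Thus $J_s$ is not an associated prime unless $s$ is full.

\step{Step 4: (M3).}
Take a general point $z$ of the divisor $\ell=0$. Only $s_0$ contributes at $z$, so $u_{gw}$ spans the coinvariants of $\mathcal I(gw)_{gz}$. Grouping the factors by cuspidal line shows that $\mathcal I(gw)_{gz}$ has a unique irreducible quotient. This quotient is a product of representations $\tau\times\tau^\theta$ with one further factor, as follows.
\begin{itemize}
\item In case (a), the further factor is $\rho$ if $n$ is odd, and it is absent otherwise.
\item In case (b), it is $\St[-1,1]$ or $L([1]+[0]+[-1])$.
\item In case (c), it is $\St[-\frac12,\frac12]$ if $w_h=-\frac12$, and $L([\frac12]+[-\frac12])$ if $w_h=\frac12$.
\end{itemize}
Note that $\eps=1$ when $n$ is odd. By (D2) and (D3), the quotient is distinguished in every situation listed in (M3).

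The unique invariant form on $\mathcal I(gw)_{gz}$ therefore kills its maximal proper subrepresentation. The operator $\mathcal I(w)_z\to\mathcal I(gw)_{gz}$ lands in that subrepresentation, because the two sides have different irreducible quotients. Hence $\gamma_{g,w}(z)=0$.

\step{Step 5: Generation.}
By Nakayama's lemma, it suffices to prove the following statement. If $\lambda$ is a non-zero invariant form on an irreducible $\pi$, then there are a symmetric word $w$ and a map $p\colon\mathcal I(w)\to\pi$ such that $\lambda\circ p$ is non-zero on the sections supported on the open orbit. We use induction on $n$.

Suppose first that all letters are $0$. Then $\mathfrak D$ is empty, $R$ has a single simple module, and $\Ma$ has a simple head by (D1). Also $\Ms=\Pol\otimes_S\bar S$. Propositions \ref{rigid} and \ref{spec} show that $u_w$ generates $\Ma$.

Otherwise, some antisymmetric $\varphi$ has $h_\pi(\varphi)>0$, and Lemma \ref{red} applies. On the open piece of $\tau_-\times\pi_0\times\tau_+$, the form $\lambda$ is induced by the product of the invariant pairing on $\tau_-\otimes\tau_+^\sigma$ and a non-zero invariant form on $\pi_0$. By induction, choose a word $w^0$ and a map $\mathcal I(w^0)\to\pi_0$ for the second form.

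For the pairing, let $P=MU$ be the parabolic subgroup of the cuspidal support of $\tau_+$, and let $\bar P=M\bar U$ be its opposite. By second adjointness \cite{BeK15}, restriction to the big cell identifies maps $\mathrm{Ind}_P\kappa\to\tau_+$ with maps $\kappa\to(\tau_+)_{\bar U}$. By Frobenius reciprocity, maps $\tau_+\to\mathrm{Ind}_{\bar P}\kappa'$ are maps $(\tau_+)_{\bar U}\to\kappa'$. Take $\kappa'$ to be an irreducible quotient of $(\tau_+)_{\bar U}$, take $\kappa$ to be its universal deformation, and lift $\kappa\to\kappa'$ by projectivity.

This gives a word $v$ and maps $\mathcal I(v)\to\tau_+$ and $\mathcal I(v^\theta)\to\tau_-$, where $v^\theta$ is the mirror image of $v$. The resulting pairing is non-zero on sections supported on the open orbit of the product of the two flag varieties. By induction in stages, the word $w=v\,w^0\,v^\theta$ and the product of the three maps have the required property.
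\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
Propositions \ref{rigid}, \ref{spec} and \ref{autprop} give $\Ma\cong\Ms$.

Projective representations of $G$ restrict to projective representations of $H$. So the $H$-coinvariants of a projective resolution of $\pi$ compute $H_*(H,\pi)$. We may take the terms to be finitely generated. Their coinvariants are then finite over the Bernstein centre, by Step 1. Completion is exact on such modules and does not change the homology. Hence $H_j(H,\pi)=\mathrm{Tor}_j^R(\Ma,[\pi])$. Dualizing gives Theorem \ref{A}.

In particular, $L(\m)$ is distinguished if and only if $L_\m$ is a quotient of
\[
\bigoplus_\n L_\n\otimes\Ext^*_\K(\C_{\X^+},\IC_\n).
\]
The radical of $R$ consists of the morphisms of positive degree between the $\IC_\n$. This gives Theorem \ref{B}.
\end{proof}

\part{Distinction and relevance}

\section{Proof of sufficiency}

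Let $\m$ be strongly relevant. Choose $(x,\xi)$ in the interior of $\Lambda^\eps_\m$ in $\Lambda^\eps$. We show that $L_\m$ is a quotient of $\Ms$.

\step{Step 1: A map to the stalk.}
Choose $\dagger$-stable decompositions $\X=[\g,x]\oplus\mathbf N$ and $\g=\g_x\oplus\mathfrak u$. The map $(a,b)\mapsto e^a(x+b)e^{-a}$ identifies a neighbourhood of $x$ in $\X$ with a neighbourhood of $0$ in $\mathfrak u\times\mathbf N$. It identifies $\X^+$ with $\mathfrak u^-\times\mathbf N^+$.

Regard $\mathbf N$ as the slice through $x$. Forgetting equivariance and applying the Thom isomorphism, we obtain $R$-linear maps
\[
\Ms\longrightarrow H^*_{\mathbf N^+}(\mathcal L|_{\mathbf N})_x\longrightarrow H^*(\mathcal L)_x ,
\]
where the middle term is local cohomology. The composite is non-zero on the class $c_w$ built in Step 4 of Proposition \ref{spec}.

Each complex $P_\n=\IC_\n|_{\mathbf N}[-\dim O_\m]$ is perverse. Its stalk at $x$ lies in negative degrees if $\n\neq\m$, and it is $\C$ in degree $0$ if $\n=\m$. So it suffices to prove that
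\begin{equation}\label{van}
H^j_{\mathbf N^+}(P_\n)_x\longrightarrow H^j(P_\n)_x\quad\text{is zero for } j<0 .
\end{equation}
Indeed, the image of $\Ms$ is then exactly $L_\m$.

\step{Step 2: An isolated critical point.}
Let $f(x+b)=\mathrm{tr}(\xi b)$ for $b\in\mathbf N$. Since $\xi$ is skew-adjoint, $f$ vanishes on $\mathbf N^+$. Let $x'\in x+\mathbf N^+$ be near $x$, and suppose that $x'$ is critical for $f$ on the intersection of its orbit with the slice. Then some $\xi'\in\Y$ commutes with $x'$ and defines the same linear form as $\xi$ on $\mathbf N$.

The map $\mathrm{ad}\,x'$ is injective on $\mathbf N^\perp$, uniformly for $x'$ near $x$. Moreover
\[
[x',\xi'-\xi]=-[x'-x,\xi].
\]
So $\xi'$ is unique and close to $\xi$. The element $-\xi'^\dagger$ has the same properties as $\xi'$, so $\xi'$ is skew-adjoint. Thus $(x',\xi')$ is a point of $\Lambda^\eps$ near $(x,\xi)$. By our choice of $(x,\xi)$, the element $x'$ has type $\m$. Hence $x'=x$.

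\step{Step 3: Vanishing cycles.}
The complex $\phi_fP_\n=(R\Gamma_{\mathrm{Re}f\ge0}P_\n)|_{f=0}$ is perverse, and it is supported on the stratified critical locus of $f$ \cite[Sections 8.6 and 10.3]{KS90}. Since $f$ vanishes on $\mathbf N^+$, the map in \eqref{van} factors through $H^j_{\mathbf N^+}(\phi_fP_\n)_x$.

By Step 2, the support of $\phi_fP_\n$ meets $\mathbf N^+$ only at $x$, locally. So this group is the costalk of a perverse sheaf at a point, and it vanishes for $j<0$. This proves \eqref{van}, and with it the first half of Theorem \ref{C}. \qed

\section{Proof of necessity}

\subsection{Stability}
We view points of $\Lambda$ as modules $A$ over the preprojective algebra. Let $h_A(\psi)$ be the maximum of $\psi$ on the dimension vectors of the submodules of $A$. We use the following theorem \cite{BK12,BKT14,TW16}:
\begin{equation}\label{MV}
h_{L(\m)}=h_A\quad\text{for a general }A\in C_\m .
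\end{equation}
Both sides are the support function of the Mirkovi\'c--Vilonen polytope with Lusztig datum $\m$.

An antisymmetric $\varphi$ defines the slope $\varphi(\beta)/|\beta|$, where $|\beta|$ is the number of letters. The \emph{$\varphi$-type} of a module is the list of dimension vectors of its Harder--Narasimhan factors. It is determined by the polytope, so \eqref{MV} defines the $\varphi$-type of an irreducible $\pi$. Let $X_\varphi(\pi)\subset\Lambda^\eps$ be the set of modules with the same $\varphi$-type as $\pi$.

Call $\varphi$ \emph{generic} if two vectors $\beta,\beta'\le d$ have the same slope only when they do so for every antisymmetric form. For generic $\varphi$, two distinct segments have the same slope only if both are self-dual. In that case they are orthogonal roots.

Crawley-Boevey's formula \cite{CB00} states that
\[
\dim\Hom(A,B)+\dim\Hom(B,A)-\dim\Ext^1(A,B)=(\dim A,\dim B).
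\]
It shows that a stable module has the dimension vector of a segment, and that it is determined by this vector. It also shows that, for generic $\varphi$, there are no extensions between stable modules of the same slope. So the semistable modules of a given dimension vector form at most one orbit.

\begin{lemma}\label{ext}
Let $U\subset V$ be a graded isotropic subspace. Consider the points of $\Lambda^\eps$ that preserve $U$. Let $A$ and $A_0$ be the induced modules on $U$ and on $U^\perp/U$, and let $A^\theta$ be the module on $V/U^\perp$. Over the locus of $(A,A_0)$ where $\Hom(A,A_0)=\Hom(A,A^\theta)=0$, these points form an iterated affine bundle.
\end{lemma}
\begin{proof}
Write $V=U\oplus(U^\perp/U)\oplus U^*$. The $(1,2)$ block of the equation $[x,\xi]=0$ is linear in the $(1,2)$ blocks of $x$ and $\xi$. Its cokernel is dual to $\Hom(A,A_0)$, so its solutions form a vector bundle. The $(2,3)$ blocks are then determined by adjointness.

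The $(1,3)$ block of the equation is affine-linear in the $(1,3)$ blocks of $x$ and $\xi$, and its constant term is self-adjoint. Before adjointness is imposed, its linear part has cokernel dual to $\Hom(A,A^\theta)$, so it is surjective. It is compatible with the involutions $(x,\xi)\mapsto(x^\dagger,-\xi^\dagger)$ and $\dagger$. Hence it is also surjective on their fixed spaces.
\end{proof}

The first step of this proof shows that, for generic $\varphi$, the modules of a given $\varphi$-type form an irreducible subset of $\Lambda$. By \eqref{MV}, this subset is dense in $C_\m$ when the type is that of $L(\m)$.

For a module in $\Lambda^\eps$, the map $B\mapsto B^\perp$ on submodules preserves $\varphi$. So the part of positive slope is isotropic, and its orthogonal is the part of non-negative slope. By Lemma \ref{ext}, for generic $\varphi$ the set $X_\varphi(\pi)$ is empty or is the $\K$-saturation of an irreducible set.

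\subsection{Wall-crossing}

\begin{proposition}\label{wall}
Let $\pi=L(\m)$ be distinguished. The sets $X_\varphi(\pi)$, for generic $\varphi$, are non-empty and all have the same closure.
\end{proposition}

\begin{proof}
We use induction on $n$. Let $\mathfrak a$ be the space of antisymmetric forms on the letters occurring in $\pi$. Let $\mathcal C\subset\mathfrak a$ be the closed convex cone on which $h_\pi$ vanishes.

\step{Step 1: Local constancy outside $\mathcal C$.}
Let $\varphi_0\notin\mathcal C$, and apply Lemma \ref{red} to $\varphi_0$. Let $\varphi$ be generic and near $\varphi_0$. By parts (1) and (2) of that lemma, the $\varphi$-slopes of $\tau_+$, $\pi_0$ and $\tau_-$ lie in three disjoint, decreasing ranges. The words of $\pi$ are shuffles of words of these three representations, and they include all the concatenations. So the $\varphi$-type of $\pi$ is the concatenation of their three $\varphi$-types.

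Therefore $X_\varphi(\pi)$ is the $\K$-saturation of the set of points in Lemma \ref{ext} for which $A$ has the $\varphi$-type of $\tau_+$ and $A_0\in X_\varphi(\pi_0)$. The two Hom spaces vanish because of the slopes.

The modules $A$ in question are dense in the component attached to $\tau_+$, whatever $\varphi$ is. By induction, $X_\varphi(\pi_0)$ is non-empty and its closure does not depend on $\varphi$. Lemma \ref{ext} now shows that $X_\varphi(\pi)$ is non-empty and that its closure is the same for all generic $\varphi$ near $\varphi_0$.

\step{Step 2: The case $\dim\mathfrak a\ge2$.}
If $\varphi$ and $-\varphi$ both lie in $\mathcal C$, then $\varphi$ vanishes on all initial subwords, so $\varphi=0$. Thus $\mathcal C$ contains no line. Its complement is therefore connected, and $\mathcal C$ is the convex hull of its boundary.

By Step 1, the sets $X_\varphi(\pi)$ for generic $\varphi\notin\mathcal C$ have a common closure $\bar X$. There are finitely many of these sets, so a general $A\in\bar X$ lies in all of them. Then $h_A=h_\pi$ outside $\mathcal C$. By continuity $h_A$ vanishes on $\partial\mathcal C$, and by convexity it vanishes on $\mathcal C$.

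For generic $\varphi\in\mathcal C$, the set $X_\varphi(\pi)$ is the semistable locus. It is open and consists of one $\K$-orbit. It contains $A$, so its closure is also $\bar X$.

\step{Step 3: The case $\dim\mathfrak a\le1$.}
The letters lie in $\{-i,0,i\}$ for some $i$. Unless $i=\frac12$ or $i=1$, we have $\Lambda^\eps=\{0\}$ and there is nothing to prove.

In the two remaining cases, we show that $C_\m$ has an open orbit and that this orbit meets $\Lambda^\eps$. The intersection is then open in $\Lambda^\eps$. By \eqref{MV} it lies in every $X_\varphi(\pi)$, and so it is dense in each of them.

The modules we need are those attached to Speh representations. The module of a self-dual $x$-segment has a symmetric form that makes $x$ self-adjoint and $\xi$ skew-adjoint. So does the $\xi$-segment $[-1,1]$. The $\xi$-segment $[-\frac12,\frac12]$ has a skew form with this property. So does the module $D$ with basis $v,xv,\xi v,x\xi v$ and $v$ of degree $0$. By (D3), the symmetry of the form is $\eps$ exactly when the corresponding Speh representation is distinguished. Two copies of any of these modules carry forms of both symmetries.

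Let $i=\frac12$. Then $\pi$ is a product of two kinds of Speh representations, and the open orbit is the corresponding direct sum. Now (D3) gives the result.

Let $i=1$. Write
\[
\m=r([1]+[-1])+e([0,1]+[-1,0])+b[-1,1]+s[0],\qquad c=\min(r,s).
\]
The open orbit is the direct sum of:
\begin{itemize}
\item $e$ copies of $D$;
\item $b$ copies of the $x$-segment $[-1,1]$, and $c$ copies of the $\xi$-segment $[-1,1]$;
\item $s-c$ copies of $[0]$, and $r-c$ copies of $[1]\oplus[-1]$.
\end{itemize}
Indeed, the modules in the first two items are projective and injective for the quiver with vertices $-1,0,1$. The remaining summands have no extensions among themselves. We must show that $e$ is even if $\eps=1$, and that $b$, $c$ and $s$ are even if $\eps=-1$.

The representation $\pi$ is a quotient of $\rho_1^{\times r}\times\pi_0\times\rho_{-1}^{\times r}$. Here $\pi_0$ is the product of the Speh representations for $D$, $[-1,1]$ and $[0]$, with multiplicities $e$, $b$ and $s$. No word of $\pi_0$ begins with $-1$ or ends with $1$. So only the open orbit contributes in (D4), and $\pi_0$ is distinguished. Now (D3) gives the required parity of $e$, $b$ and $s$.

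The Zelevinsky classification also exhibits $\pi$ as a quotient of $\rho_{-1}^{\times r'}\times\pi_0'\times\rho_1^{\times r'}$, with $r'=b+r-c$. Here $\pi'_0$ is the product of $c$ copies of $L([1]+[0]+[-1])$, of $e$ copies of the representation for $D$, and of copies of $\rho$. The same argument gives the required parity of $c$.
\end{proof}

\begin{proof}[Proof of the second half of Theorem \ref{C}]
Take a generic $\varphi$ whose values on the letters are strictly decreasing. Its stable modules are the $x$-segments. A segment has no non-trivial $x$-extension with a submodule of larger slope. So the $\varphi$-type of a module determines the type of $x$. In the same way, the $(-\varphi)$-type determines the type of $\xi$.

By Proposition \ref{wall}, the set $X_\varphi(\pi)\cap X_{-\varphi}(\pi)$ is non-empty. Each of its points has the same two types as a general point of $C_\m$, namely $(\m,\m^t)$.
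\end{proof}

\section{Proof of Corollary \ref{D}}

(1) The Fourier transform from $\X$ to $\Y$ is an equivalence on equivariant conic complexes. It takes $\C_{\X^+}$ to a shift of $\C_{\Y^-}$. It takes $\IC_\m$ to the intersection complex of type $\m^t$ \cite{EM97}.

Multiply the form on $V_i\times V_{-i}$ by signs that alternate with $i$, and reverse the grading. This identifies $(\Y,\Y^-)$ with the pair $(\X,\X^+)$ for the sign $\eps$ if $I=\Z$, and for the sign $-\eps$ if $I=\frac12+\Z$. By (D3), twisting by a character that extends $\eta$ changes the sign of the line. Now apply Theorem \ref{B}.

\smallskip
(2) and (3). Let $x\in\X^+$ have type $\m$. Its $\K$-orbit has dimension $\dim\g^--\dim\g_x^-$. The fibre of $\Lambda^\eps$ over $x$ is the annihilator of $[\g^+,x]$ in $\Y^-$. Hence $\dim\Lambda^\eps_\m$ equals a constant plus the trace of $\dagger$ on $\g_x$.

Identify $\g_x$ with the space of degree zero bilinear forms for which $x$ is self-adjoint. Then $\dagger$ becomes $\eps$ times transposition. A Jordan block $[a,b]$ carries a non-zero form of this kind exactly when $a\le0\le a+b$. That form is unique up to scalar, and it is symmetric. Therefore
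\[
\dim\Lambda^\eps_\m=\text{constant}+\tfrac{\eps}{2}\,(r(\m)+s(\m)).
\]
Here $s(\m)$ counts the self-dual segments, and $r(\m)$ counts the segments with $a\le0\le b$.

If $I=\Z$, then $r(\m)=d_0$. If $I=\frac12+\Z$, then $r(\m)$ is the rank of $x$ on $V_{-1/2}$, which cannot drop on passing to a larger orbit. So, under the hypothesis of (2) or of (3), we have $\dim\Lambda^\eps_\n\le\dim\Lambda^\eps_\m$ whenever $O_\m\subset\overline{O_\n}$. Also $\Lambda^\eps_\m$ is non-empty. It therefore does not lie in the union of the boundaries of the other strata. Thus $\m$ is strongly relevant, and Theorem \ref{C} applies.

For the converse in (2), a distinguished $L(\m)$ has $\Lambda^\eps_\m\neq\emptyset$. When $\eps=-1$, the multiplicity space of each self-dual segment is then symplectic, so it has even dimension.

\smallskip
(4) Let $A$ lie in the open orbit. Since $\m$ is self-dual, $A\cong A^\theta$. So $A$ carries a non-degenerate form for which $x$ is self-adjoint and $\xi$ is skew-adjoint. The symmetric and skew parts of this form have the same adjointness properties. One of them is non-degenerate, because $\mathrm{End}(A)$ is local.

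For the corresponding sign, the open orbit meets $\Lambda^\eps$, so $\m$ is strongly relevant. Apply Theorem \ref{C} to $L(\m)$ or to its twist by a character extending $\eta$. \qed

\end{document}
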